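\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,xspace}
\usepackage[shortlabels]{enumitem}

\title{A relatively amenable subgroup which is not amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\sleq}{\leqslant}
\newcommand{\normal}{\trianglelefteq}
\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\tdlcsc}{t.d.l.c.s.c.\@\xspace}
\DeclareMathOperator*{\Av}{\mathbb{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sz}{sz}
\DeclareMathOperator{\Aut}{Aut}
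\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sub}{Sub}

\begin{document}

\begin{abstract}
P-E. Caprace and N. Monod ask whether a relatively amenable closed subgroup of a locally compact group must be amenable, and whether amenability passes to Chabauty limits. We answer both questions in the negative. We construct an explicit compactly generated, totally disconnected, locally compact group in which a sequence of discrete elementary amenable subgroups converges to a discrete non-amenable subgroup.
\end{abstract}

\maketitle

\section{Introduction}

The following weakening of amenability is due to P-E. Caprace and N. Monod \cite{CM14}.

\begin{defn}
Let $G$ be a locally compact group. A closed subgroup $H$ is \textbf{relatively amenable} in $G$ if, whenever $G$ acts continuously and affinely on a non-empty compact convex subset of a locally convex space, $H$ has a fixed point in that subset. One writes $G\in\X$ if all relatively amenable closed subgroups of $G$ are amenable.
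\end{defn}

The class $\X$ is known to be very large.

\begin{thm}[Caprace--Monod, {\cite[Theorem 2]{CM14}}]\label{thm:CM}
Discrete groups and groups amenable at infinity belong to $\X$, as do closed subgroups of members of $\X$. If $N\normal G$ is closed and either amenable or connected, then $G\in \X$ if and only if $G/N\in\X$.
\end{thm}

\begin{thm}[Wesolek, {\cite{W17}}]\label{thm:W}
Let $\Y$ be the class generated from compact, discrete, and connected groups by extensions and directed unions of open subgroups. Then $\Y\subseteq\X$, and $\Y$ is stable under closed subgroups and Hausdorff quotients.
\end{thm}

Relative amenability passes to limits in the Chabauty space $\Sub(G)$ of closed subgroups, so these theorems give partial positive answers to both of the following questions. The second is one of the motivations of \cite{CM14}, and it opens the problem list \cite{CM18}.

\begin{quest}[Caprace--Monod]\label{quest}
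\
\begin{enumerate}[(1)]
\item Does every locally compact group belong to $\X$?
\item Do the amenable subgroups always form a closed subset of $\Sub(G)$?
\end{enumerate}
\end{quest}

For second countable $G$, the subset in (2) is Borel, by a theorem of Wesolek \cite[Theorem A.1]{BDL16}. We show that the answer to both questions is no.

\begin{thm}\label{thm:main}
There are a compactly generated, second countable, totally disconnected, locally compact group $G$, a finitely generated abelian subgroup $A\sleq G$, and a convergent sequence $c_k\to b$ in $G$ such that
\begin{enumerate}[(a)]
\item each $H_k:=\langle A,c_k\rangle$ is discrete and elementary amenable, and
\item $H:=\langle A,b\rangle$ is discrete and non-amenable.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Let $G$ and $H$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[(a)]
\item $H$ is relatively amenable in $G$. In particular, $G\notin\X$.
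\item The set of amenable subgroups is not closed in $\Sub(G)$.
\item $G$ is a quotient of a member of $\X$ by a discrete normal subgroup. Thus $\X$, unlike $\Y$, is not stable under quotients.
\end{enumerate}
\end{cor}

The group $H$ is modeled on the spinal groups of Grigorchuk and Bartholdi--\v{S}uni\'k \cite{BS01}. It acts on a rooted tree, $A$ translates the first level, and $b$ fixes a ray and performs translations just off that ray. The new feature is that each letter of the tree carries a finitely supported function on the boundary of the tree itself. This makes room for a profinite group $U$ commensurated by $H$. For each $k$, some element of $U$ cancels the torsion part of the translations which $b$ performs at level $k$, and these elements tend to $1$. Canceling a single level makes the group elementary amenable.

When all levels are present, we prove non-amenability by bounding the norm of an average of conjugates of $b$. Commutation relations compare this average with averages over larger and larger sets of conjugates, with summable errors. The representation we use comes from an affine action on finitely supported functions, as in Juschenko--Monod \cite{JM13}. The estimates rest on an operator-valued form of the expander mixing lemma and on an inequality familiar from Powers' averaging argument \cite{P75}. Non-amenable directed groups on trees of unbounded valency appear in work of Brieussel \cite{B09}, where non-amenability comes from free subgroups.

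\section{Generalities on locally compact groups and operators}

We write ``\tdlcsc'' for totally disconnected, locally compact, and second countable. The elementary amenable groups form the smallest class of abstract groups which contains the finite and the abelian groups and is stable under subgroups, quotients, extensions, and directed unions.

We topologize groups by means of the next lemma. It follows from \cite[III, \S1.2, Proposition 1]{Bou}, since its hypothesis makes the filter of identity neighborhoods of $U$ invariant under conjugation.

\begin{lem}\label{lem:top}
Let $G$ be a group generated by a second countable profinite group $U$ and a finite set $S$. Suppose conjugation by each $s\in S$ restricts to a topological automorphism of some open subgroup of $U$. Then $G$ has a unique group topology for which $U$, with its given topology, is an open subgroup. This makes $G$ a compactly generated \tdlcsc group.
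\end{lem}

For a second countable locally compact group $G$, the space $\Sub(G)$ is compact and metrizable. If $H_k\to H_\infty$ in $\Sub(G)$, then $H_\infty$ is the set of limits of convergent sequences $(g_k)$ with $g_k\in H_k$.

The symbol $\Av$ denotes the average over a finite set. If an amenable discrete group acts on a non-empty set $V$, then $\ell^2(V)$ has almost invariant vectors, so every average of group elements has norm $1$ on $\ell^2(V)$.

\begin{lem}\label{lem:proj}
Let $p_1,\dots,p_n$ be orthogonal projections on a Hilbert space with $\|\sum_l p_l\|\sleq R$, and let $S_1,\dots,S_n$ be operators of norm at most $1$. Then $\sum_l p_lS_l$ and $\sum_l S_lp_l$ have norm at most $\sqrt{Rn}$.
\end{lem}
\begin{proof}
The first sum is the product of the row $(p_l)$, of norm at most $\sqrt R$, with the column $(S_l)$, of norm at most $\sqrt n$. For the second, take adjoints.
\end{proof}

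Throughout, $\F$ is the field with five elements, and $e(t):=\exp(2\pi\sqrt{-1}\,t/5)$ for $t\in\F$. For a set $P$, we denote by $\F[P]$ the space of finite formal sums $h=\sum_{s\in P} h(s)\delta_s$. By the Schwartz--Zippel lemma \cite{S80}, a non-zero polynomial of degree at most two vanishes on at most $2/5$ of the points of $\F^d$.

\section{The group $G$}\label{sec:G}

We start with some numerical data. For $j\geq 1$, put
\[
N_j:=5^{j+3},\qquad I_j:=\F^{11N_j},\qquad A_j:=\Z\times I_j.
\]
We view $\Z$ and $I_j$ as subgroups of $A_j$ and call $n$ the \textbf{layer} of $(n,i)\in A_j$.

Choose a map $\omega_j:A_j\to I_{j+1}$, vanishing outside the layers $1,\dots,N_j$, such that the $55N_j^2$ coordinate functions of $\omega_j(1,\cdot),\dots,\omega_j(N_j,\cdot)$ are pairwise distinct monomials of degree two on $I_j$. This is possible because there are more than $(11N_j)^2/2$ such monomials.

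Next put $m:=j+4$. As $100m(m+1)\sleq 11N_j$, we may choose disjoint sets $C_0,\dots,C_m$ of coordinates of $I_j$, each of size $100m$. Define $\psi_j:I_j\to\F^{m+1}$ by
\[
\psi_j(i):=\Big(\sum_{t\in C_l}(i_t^2+i_t^3)\Big)_{0\sleq l\sleq m}.
\]
Using base five expansions, identify $\F^{m+1}$ with $\{0,\dots,N_{j+1}-1\}\times \F$. Define $\varphi_j:A_j\to\Z$ and $u_j:A_j\to\F$ by $(\varphi_j(0,i),u_j(0,i)):=\psi_j(i)$ on the layer $0$, and by zero elsewhere. We record that
\begin{equation}\label{eq:vanish}
\begin{aligned}
&\omega_j(n,i)=0 &&\text{if } n\sleq 0\text{ or } i=0,\\
&\varphi_j(n,i)=0\text{ and } u_j(n,i)=0 &&\text{if } n\neq 0\text{ or } i=0.
\end{aligned}
\end{equation}
The precise choice of these maps will only matter in Section~\ref{sec:H}.

\medskip
We now build the tree. A \textbf{letter} of level $j$ will be a pair $(a,h)$ with $a\in A_j$; its layer is that of $a$, and the letter $(0,0)$ is written $0$. Put $X_j^0:=A_j\times\{0\}$. Given the sets $X_j^t$ for all $j$, let $P_j^t$ be the set of sequences $x_jx_{j+1}\cdots$ with $x_l\in X_l^t$ and $x_l=0$ for almost all $l$. Let $X_j^{t+1}$ be the set of pairs $(a,h)\in A_j\times\F[P_j^t]$ such that every sequence in $\supp h$ begins with a letter whose layer is less than that of $a$. These sets increase with $t$, and we put $X_j:=\bigcup_t X_j^t$.

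A \textbf{vertex} is a finite word $x_1\cdots x_j$ with $x_l\in X_l$; the vertices form a rooted tree $T$. A \textbf{point} is an element of $P:=\bigcup_tP_1^t$, that is, an infinite word which is eventually $0$. We write $r_j$ for the prefix of length $j$ of a point $r$, and we set
\[
o:=000\cdots\in P,\qquad V:=\F[P].
\]
Suppose $w$ is a vertex of length $j\geq1$ with parent $w^-$ and last letter $(a,h)$. We call $a(w):=a$ the \textbf{label} of $w$, write $n(w)$ for its layer, and let $h_w\in V$ be obtained from $h$ by prefixing $w^-$ to each sequence. Thus $h_w$ is supported in
\[
D(w):=\{s\in P\mid s_{j-1}=w^-\text{ and } n(s_j)<n(w)\}.
\]
The set $D(w)$ depends only on $w^-$ and $a(w)$. To specify a vertex $w$ is to specify $w^-$, $a(w)$, and an arbitrary vector $h_w$ supported in $D(w)$.

Define the \textbf{size} of a letter recursively by $\sz(a,h):=\sum_{s\in\supp h}(1+\sz(s))$, where the size of a word is the sum of the sizes of its letters. Every point in $\supp h_w$ has smaller size than $w$. By \emph{induction on $T$}, we mean induction on the size and then on the length.

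\begin{defn}
A \textbf{portrait} is a function $\alpha$ on $T$ which takes values in $A_{j+1}$ on vertices of length $j$ and which vanishes on almost all prefixes of any given point.
\end{defn}

We consider maps $g:T\to T$ which preserve lengths, commute with $w\mapsto w^-$, and take the prefixes of each point $r$ to the prefixes of a point $gr$. We call these \textbf{tree maps} and write $g_*$ for the linear map on $V$ with $g_*\delta_r=\delta_{gr}$.

\begin{lem}\label{lem:exist}
For each $v\in V$ and each portrait $\alpha$, there is a unique tree map $g=[v,\alpha]$ such that
\begin{equation}\label{eq:action}
a(gw)=a(w)+\alpha(w^-)\quad\text{and}\quad h_{gw}=g_*h_w+v|_{D(gw)}
\end{equation}
for all non-root vertices $w$. The map $g$ is injective and determines $v$ and $\alpha$. If $g'=[v',\alpha']$, then
\begin{equation}\label{eq:product}
gg'=[v+g_*v',\ \alpha\circ g'+\alpha'].
\end{equation}
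\end{lem}
\begin{proof}
The formulas \eqref{eq:action} define $gw$ by induction on $T$, subject to two checks. First, suppose $g$ is defined on all prefixes of a point $r$. For large $j$, the label $a(r_j)$, the vector $h_{r_j}$, and $\alpha(r_{j-1})$ vanish. So does $v|_{D(gr_j)}$, because the sets $D(gr_j)$ are pairwise disjoint. Hence $gr$ is a point. Second, $g$ preserves differences of labels of siblings, so $g_*h_w$ is supported in $D(gw)$.

Suppose $gw=gw'$. We induct on the larger of the two sizes and then on the length. The induction hypothesis gives $w^-=w'^-$, so $a(w)=a(w')$ and $g_*h_w=g_*h_{w'}$. It also shows that $g$ is injective on $\supp h_w\cup\supp h_{w'}$. Thus $h_w=h_{w'}$ and $w=w'$.

The map $g$ determines $\alpha$ by \eqref{eq:action}. It determines $v$ because every point lies in $D(gw)$ for some $w$ of length one. Finally, injectivity gives $g^{-1}(D(gw))=D(w)$ for all $w$, so $g_*(v'|_{D(g'w)})=(g_*v')|_{D(gg'w)}$. Hence $gg'$ satisfies \eqref{eq:action} for the pair in \eqref{eq:product}.
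\end{proof}

The maps $[v,\alpha]$ form a monoid; let $W$ be its group of units. By \eqref{eq:product}, $W$ acts on $V$ by the affine transformations
\[
g\cdot h:=g_*h+v.
\]
We call $v$ the \textbf{translation part} of $g$, and say $g$ is \textbf{linear} if $v=0$. We embed $A:=A_1$ in $W$ by sending $a$ to the linear element whose portrait is $a$ at the root and zero elsewhere.

We require several specific portraits. For $j\geq1$, points $r,s$, and a vertex $w$, put
\begin{align*}
u_{j,r}(s)&:=u_j(a(s_j)-a(r_j)) &&\text{if } s_{j-1}=r_{j-1},\\
\varphi_{j,r}(w)&:=\varphi_j(a(w)-a(r_j)) &&\text{if } w^-=r_{j-1},\\
\gamma_{j,r}(w)&:=\omega_j(a(w)-a(r_j)) &&\text{if } w^-=r_{j-1},
\end{align*}
with the value zero in all other cases. By \eqref{eq:vanish}, we have $\gamma_{j,r}(w)=0$ unless $r\in D(w)$, and
\begin{equation}\label{eq:first}
u_{j,r}(s)=0\quad\text{unless $j$ is the first level at which $r$ and $s$ differ.}
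\end{equation}
For an arbitrary function $f\in\F^P$ and a point $r$, define
\[
\partial_jf(w):=\sum_{s\in P}f(s)\,h_w(s)\,\gamma_{j,s}(w),\qquad \partial f:=\sum_{j\geq1}\partial_jf,\qquad \beta_r:=\sum_{j\geq1}(\partial_ju_{j,r}-\varphi_{j,r}).
\]
All of these vanish at the root, and the terms of index $j$ are supported on vertices of length $j$. They are portraits: $\partial_jf(w)=0$ when $h_w=0$, and $\varphi_{j,r}(s_j)=0$ unless $j$ is the first level at which $r$ and $s$ differ.

\begin{lem}\label{lem:rules}
Let $g=[v,\alpha]$, $r\in P$, $f\in\F^P$, and $j\geq1$.
\begin{enumerate}[(a)]
\item $u_{j,gr}\circ g=u_{j,r}$, $\ \varphi_{j,gr}\circ g=\varphi_{j,r}$, and $\gamma_{j,gr}\circ g=\gamma_{j,r}$.
\item $(\partial_jf)\circ g=\partial_j(f\circ g)+\sum_s f(s)v(s)\,\gamma_{j,s}\circ g$.
\item $\beta_{gr}\circ g=\beta_r+\sum_{l,s}u_{l,gr}(s)v(s)\,\gamma_{l,s}\circ g$.
\item If $\partial_jf=0$, then $f=0$.
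\end{enumerate}
\end{lem}
\begin{proof}
Claim (a) holds because $g$ is injective and preserves differences of labels of siblings. For (b), substitute \eqref{eq:action} in the definition of $\partial_jf(gw)$ and use (a); the restriction of $v$ to $D(gw)$ may be dropped since $\gamma_{j,s}(gw)=0$ for $s\notin D(gw)$. Claim (c) follows from (a) and (b). For (d), given $s\in P$, choose a child $w$ of $s_{j-1}$ with $\gamma_{j,s}(w)\neq0$ and $h_w=\delta_s$. Then $\partial_jf(w)=f(s)\gamma_{j,s}(w)$.
\end{proof}

For $f\in\F^P$, set $\hat f:=[0,\partial f]$, and let $U:=\{\hat f\mid f\in\F^P\}$. By Lemma~\ref{lem:rules}(d), the map $f\mapsto \hat f$ is injective. We use it to give $U$ the product topology of $\F^P$.

\begin{prop}
$U$ is a subgroup of $W$ and a second countable profinite group.
\end{prop}
\begin{proof}
By \eqref{eq:product} and Lemma~\ref{lem:rules}(b),
\begin{equation}\label{eq:U}
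\hat f_1\hat f_2=[0,\partial(f_1\circ\hat f_2+f_2)],
\end{equation}
so $U$ is a monoid. Induction on $T$ shows that, for each vertex $w$, the vertex $\hat fw$ depends on only finitely many values of $f$. The same then holds for points: if the letters of $r$ are $0$ from level $j$ on, then those of $\hat fr$ are $0$ from level $j+1$ on. In particular, $Ur$ is finite. Each $\hat f$ maps $Ur$ injectively into itself, hence onto itself, so $\hat f$ permutes $P$. By \eqref{eq:U}, the function $-f\circ\hat f^{-1}$ gives a left inverse of $\hat f$ in $U$. Therefore $U$ is a group.

We have seen that $U\to\Sym(P)$ is continuous for the topology of pointwise convergence. It is injective, and $U$ is compact, so it is a homeomorphism onto a compact subgroup. As $P$ is countable, the proposition follows.
\end{proof}

Call a vertex or a point \textbf{plain} if all of its letters have the form $(a,0)$. Linear elements preserve plainness. For a plain point $r$, define
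\[
b_r:=[\delta_r,\beta_r].
\]

\begin{lem}\label{lem:br}
Let $r$ be a plain point.
\begin{enumerate}[(a)]
\item $b_r$ belongs to $W$ and fixes $r$, and $\beta_r$ vanishes on the prefixes of $r$.
\item If $z=[0,\zeta]\in W$ and $\zeta\circ b_r=\zeta$, then $zb_rz^{-1}=b_{zr}$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\beta_r(r_j)=0$ because $h_{r_j}=0$ and $\varphi_j(0)=0$. Since $r\notin D(r_j)$, the maps $g_t:=[t\delta_r,t\beta_r]$, for $t\in\Z$, all fix $r$. Lemma~\ref{lem:rules}(c) and \eqref{eq:first} give $\beta_r\circ g_t=\beta_r$. Hence $g_tg_{t'}=g_{t+t'}$, and (a) follows. For (b), both $zb_r$ and $b_{zr}z$ equal $[\delta_{zr},\zeta+\beta_r]$.
\end{proof}

\begin{defn}
Put $b:=b_o$ and, for $k\geq1$, put $c_k:=\hat f_k\,b$ where $f_k:=-u_{k,o}$. Define subgroups of $W$ by
\[
G:=\langle U,A,b\rangle,\qquad H:=\langle A,b\rangle,\qquad H_k:=\langle A,c_k\rangle.
\]
\end{defn}

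Since $f_k(o)=0$ and $f_k\circ b=f_k$, Lemma~\ref{lem:rules} gives $c_k=[\delta_o,\beta_o-\partial u_{k,o}]$. For $a\in A$, the same lemma yields
\begin{equation}\label{eq:conj}
aba^{-1}=[\delta_{ao},\beta_{ao}]\quad\text{and}\quad ac_ka^{-1}=[\delta_{ao},\beta_{ao}-\partial u_{k,ao}].
\end{equation}

\begin{prop}\label{prop:G}
The group $G$ has a compactly generated \tdlcsc group topology in which $U$ is a compact open subgroup. Moreover, $c_k\to b$, and $H_k\cap U=\{1\}$ for all $k$.
\end{prop}
\begin{proof}
For $a\in A$, we have $a^{-1}\hat fa=\widehat{f\circ a}$. If $f(o)=0$, then Lemma~\ref{lem:rules} gives
\[
\hat f\,b=[\delta_o,\ \partial(f\circ b)+\beta_o]=b\,\widehat{f\circ b},
\]
where we use that every element of $U$ fixes $o$. Thus $A$ acts on $U$ by topological automorphisms, and $b$ acts by a topological automorphism on the open subgroup $\{\hat f\mid f(o)=0\}$. Lemma~\ref{lem:top} now provides the topology.

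By \eqref{eq:first}, the functions $f_k$ tend to $0$ pointwise, so $c_k\to b$.

On vertices of length $k$, the portrait of $c_k$ equals $-\varphi_{k,o}$ and so takes values in $\Z$. By \eqref{eq:product}, the portrait of every element of $H_k$ takes values in $\Z$ on these vertices. If $\hat f\in H_k$, then $\partial_kf$ takes values in $\Z\cap I_{k+1}=\{0\}$, so $f=0$ by Lemma~\ref{lem:rules}(d).
\end{proof}

\section{The groups $H_k$}

Our goal in this section is to show that each $H_k$ is elementary amenable. We first give a way to recognize abelian subgroups.

\begin{lem}\label{lem:abelian}
Let $\Delta\sleq W$ be generated by a set $S$, and let $K\normal\Delta$ consist of linear elements. If the portrait of each element of $S$ is a $K$-invariant function on $T$, then $K$ is abelian.
\end{lem}
\begin{proof}
Let $\mathcal I$ be the additive group of $K$-invariant portraits. As $K$ is normal, $\alpha\circ g\in\mathcal I$ for all $\alpha\in\mathcal I$ and $g\in\Delta$. By \eqref{eq:product}, the elements of $\Delta$ with portrait in $\mathcal I$ form a subgroup, which must be $\Delta$. By \eqref{eq:product} again, taking portraits is a homomorphism $K\to\mathcal I$. It is injective since the elements of $K$ are linear.
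\end{proof}

The constructions of Section~\ref{sec:G} apply equally to any tail of the sequence $(A_j,\omega_j,\varphi_j,u_j)_{j\geq1}$, renumbered to start at $1$. The statements of this section are proved for all tails at once. A prime will mark the objects obtained by deleting the first term; for instance, $A'=A_2$.

For $g=[v,\alpha]\in W$ and $x\in X_1$, define the \textbf{section} $g|_x$ by $g(xw)=(gx)(g|_x\,w)$. By \eqref{eq:action}, it has portrait $w\mapsto\alpha(xw)$ and translation part $s\mapsto v((gx)s)$. We have
\begin{equation}\label{eq:section}
(g_1g_2)|_x=g_1|_{g_2x}\ g_2|_x,
\end{equation}
so sections lie in $W'$.

Let $\tau:=\hat 1$, where $1\in\F^P$ is the constant function. This element commutes with $A$, and its portrait $\partial1$ is invariant under all linear elements. Elements of $A$ have trivial sections, and $\tau|_x=\partial 1(x)\,\tau'$ for all $x\in X_1$. For $x\neq0$ and $k\geq2$, the definitions of the portraits give
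\begin{equation}\label{eq:table}
\begin{aligned}
b|_0&=b', &\qquad b|_x&=\beta_o(x)\in A',\\
c_1|_0&=b', & c_1|_x&\in\langle\Z,\tau'\rangle,\\
c_k|_0&=c'_{k-1}, & c_k|_x&\in A'.
\end{aligned}
\end{equation}
For the middle row, note that the portrait of $c_1$ takes the value $-\varphi_1(a(x))\in\Z$ at $x$, and that $u_{1,o}$ has the constant value $u_1(a(x))$ on the points beginning with $x$. Since $I_2$ and the image of $\varphi_1$ are finite, each of $\tau$, $b$, and $c_k$ has only finitely many distinct sections.

\begin{lem}\label{lem:step}
Let $c$ be $b$ or some $c_k$. Let $\Lambda$ be generated by $c$, a subgroup $A_0\sleq A$, and possibly $\tau$. Suppose $X_1$ is partitioned into finitely many $\Lambda$-invariant sets, and that, for each of these sets, the sections of the generators at its members generate an elementary amenable group. Then $\Lambda$ is elementary amenable.
\end{lem}
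\begin{proof}
The conjugates $aca^{-1}$ with $a\in A_0$, together with $\tau$ if it is present, generate a normal subgroup with abelian quotient. It therefore suffices to fix $\ell\geq0$ and consider the subgroup $\Delta$ obtained by using only those $a$ whose layer lies in $[-\ell,\ell]$.

Say that a point or a non-root vertex lies in layer $n$ if its first letter does. The portraits of elements of $\Delta$ vanish at the root, so $\Delta$ preserves each layer. It thus acts affinely on the quotient of $V$ by the span of the layers $\geq n$. Let $\Delta_n\normal\Delta$ be the kernel of this action. It consists of the elements which fix every point in the layers $<n$ and whose translation part vanishes on those points.

By \eqref{eq:conj} and \eqref{eq:vanish}, the translation part and the portrait of each generator $aca^{-1}$ vanish on the layers $<-\ell$. By induction on $T$, this generator fixes those layers pointwise. Hence $\Delta/\Delta_{-\ell}$ is cyclic.

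The translation part of any element of $\Delta$ is supported in the layers $\sleq\ell$. So the elements of $\Delta_{\ell+1}$ are linear, and they fix the points $ao$ which occur in the generators. By \eqref{eq:conj} and Lemma~\ref{lem:rules}, they preserve the portraits of the generators. Lemma~\ref{lem:abelian} shows that $\Delta_{\ell+1}$ is abelian.

It remains to treat $\Delta_n/\Delta_{n+1}$. By \eqref{eq:action}, the group $\Delta_n$ fixes every $x\in X_1$ of layer $n$. Taking sections at all such $x$ is therefore a homomorphism on $\Delta_n$, with kernel $\Delta_{n+1}$. By \eqref{eq:section}, each element of $\Lambda$ has finitely many distinct sections, and its sections at one set of the partition lie in the corresponding elementary amenable group. Thus $\Delta_n/\Delta_{n+1}$ embeds in a finite product of groups, each consisting of the functions with finite image from a set to an elementary amenable group $E$. Such a group is a directed union of finite powers of $E$, so it is elementary amenable.
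\end{proof}

\begin{thm}\label{thm:Hk}
For every $k\geq1$, the group $H_k$ is elementary amenable.
\end{thm}
\begin{proof}
The group $\langle A,\tau\rangle$ is abelian. The group $\langle b,\tau\rangle$ fixes $o$, so taking translation parts is a homomorphism from it to $\F\delta_o$. The kernel is abelian by Lemmas~\ref{lem:rules} and~\ref{lem:abelian}. Hence $\langle b,\tau\rangle$ is metabelian.

Consider next $\Lambda:=\langle\Z,b,\tau\rangle$, where $\Z\sleq A$. The set $Q$ of points whose first label lies in $\Z$ is $\Lambda$-invariant, and it supports the translation part of each element of $\Lambda$. Therefore
\[
\Omega:=\{x\in X_1\mid a(x)\in\Z\text{ and }\supp h_x\subseteq Q\}
\]
is $\Lambda$-invariant, and it contains $0$. By \eqref{eq:vanish}, the portraits $\beta_o$ and $\partial1$ vanish on $\Omega$. The sections of the generators thus lie in $\langle b',\tau'\rangle$ on $\Omega$, and they lie in $\langle A',\tau'\rangle$ on $X_1\setminus\Omega$. By Lemma~\ref{lem:step}, $\Lambda$ is elementary amenable.

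By \eqref{eq:table}, the sections of the generators of $H_1$ lie in $\Lambda'$. For $k\geq2$, those of $H_k$ lie in $H'_{k-1}$. The theorem follows from Lemma~\ref{lem:step} by induction on $k$.
\end{proof}

\section{The group $H$}\label{sec:H}

We identify elements of $W$ with the unitary operators they induce on $\ell^2(V)$ through the affine action. Primes no longer denote tails. For a plain vertex $w$ of length $j-1$ and $a\in A_j$, we write $wa$ for the plain child of $w$ with label $a$. A plain vertex also stands for the point obtained by appending zeros, so that $b_{wa}$ is defined. Set
\[
Y_j:=\{0,\dots,N_j-1\}\times I_j,\qquad B_w:=\Av_{a\in Y_j}b_{wa}.
\]
Let $E_R$ be the orthogonal projection onto the functions supported on $\{h\in V\mid |\supp h|\sleq R\}$. It commutes with all linear elements. Define
\[
\theta_j(R):=\sup_w\|E_RB_wE_R\|,
\]
where $w$ ranges over the plain vertices of length $j-1$. This quantity is small when $j$ is large.

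\begin{lem}\label{lem:deep}
$\theta_j(R)\sleq 2\sqrt{R/|Y_j|}$.
\end{lem}
\begin{proof}
For a plain point $r$, let $p_r\sleq E_R$ be the projection corresponding to those $h$ which in addition satisfy $h(r)\neq0$. As $(b_r\cdot h)(r)=h(r)+1$, we have $(E_R-p_r)b_r(E_R-p_r)=0$. Hence
\[
E_Rb_rE_R=p_rb_rE_R+(E_R-p_r)b_rp_r.
\]
Any sum of the $p_r$ over distinct points has norm at most $R$, so Lemma~\ref{lem:proj} applies.
\end{proof}

The main estimate carries this smallness back to the root.

\begin{prop}\label{prop:rec}
For all $j\geq1$ and $R\geq0$,
\[
\theta_j(R)\sleq\max\{\theta_{j+1}(R+1),\,2/5\}+5N_j^{-1/2}.
\]
\end{prop}

We prepare the proof with three lemmas. Fix $j$ and a plain vertex $w$ of length $j-1$. Abbreviate $N:=N_j$, $I:=I_j$, $J:=I_{j+1}$, $\psi:=\psi_j$, and $m:=j+4$.

\begin{lem}\label{lem:mix}
Let $S_i(y)$, for $i\in I$ and $y\in\F^{m+1}$, be operators of norm at most $1$ such that
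\begin{equation}\label{eq:swap}
S_i(0)^*S_{i'}(0)=S_{i'}(\psi(i'-i))\,S_i(\psi(i-i'))^*\qquad\text{whenever } i\neq i'.
\end{equation}
Put $L:=\Av_iS_i(0)$ and $M:=\Av_{i,y}S_i(y)$. Then $\|Lp\|\sleq\|pM\|+N^{-1/2}$ for every orthogonal projection $p$.
\end{lem}
\begin{proof}
It suffices to show $\|L^*L-MM^*\|\sleq1/N$. Expand $S_i(y)=\sum_\lambda e(\lambda\cdot y)S_{i,\lambda}$ in characters of $\F^{m+1}$. The coefficients have norm at most $1$, and $M=\Av_iS_{i,0}$. Up to an error of norm at most $2/|I|$, which comes from the terms $i=i'$, the operator $L^*L$ equals
\[
\sum_{\lambda,\lambda'}\ \Av_{i,i'}\ F_{\lambda,\lambda'}(i'-i)\,S_{i',\lambda}S_{i,\lambda'}^*,\qquad\text{where } F_{\lambda,\lambda'}(i):=e\big(\lambda\cdot\psi(i)-\lambda'\cdot\psi(-i)\big).
\]
The term $\lambda=\lambda'=0$ is $MM^*$.

Fix any other term, and write $F$ for $F_{\lambda,\lambda'}$. The term is $|I|^{-2}$ times the product of a row of norm at most $|I|^{1/2}$, the scalar matrix $(F(i'-i))_{i',i}$, and a column of norm at most $|I|^{1/2}$. The matrix is diagonalized by the characters of $I$. So the term has norm at most the maximum over $\xi\in I$ of $|\Av_iF(i)e(\xi\cdot i)|$.

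This last average is a product of one factor for each coordinate of $I$. Choose $l$ with $(\lambda_l,\lambda'_l)\neq(0,0)$. Each $t\in C_l$ contributes the factor
\[
\Av_{x\in\F}e\big((\lambda_l+\lambda_l')x^3+(\lambda_l-\lambda_l')x^2+\xi_tx\big).
\]
The polynomial has degree two or three, so it is not constant on $\F$. The factor thus has modulus at most $(3+2\cos(\pi/5))/5<0.93$. As $0.93^{25}<1/5$, the term has norm at most $0.93^{100m}<5^{-4m}$. There are fewer than $5^{2m+2}$ such terms, and $N=5^{m-1}$, so the total error is at most $N^{-2}+2/|I|\sleq1/N$.
\end{proof}

A finitely supported function $\zeta:A_j\to J$ defines a portrait, equal to $\zeta(a(w'))$ at each child $w'$ of $w$ and to zero elsewhere. This portrait is invariant under every map $[v,\alpha]$ which fixes $w$ and has $\alpha(w)=0$. The elements $[0,\zeta]$ therefore form a group $Z\sleq W$, isomorphic to the additive group of such functions. By Lemma~\ref{lem:br}, for $z=[0,\zeta]\in Z$, $a\in A_j$, and $x\in A_{j+1}$,
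\begin{equation}\label{eq:Z}
z\,b_{wax}\,z^{-1}=b_{wa(x+\zeta(a))}.
\end{equation}
Two families of elements of $Z$ are needed. For $a\in A_j$, let $z_a$ correspond to the function $\omega_j(\,\cdot-a)$; its portrait is $\gamma_{j,r}$ for any point $r$ beginning with $wa$. For $n\in\Z$ and $\kappa\in J$, let $t_n(\kappa)$ correspond to the function equal to $\kappa$ on the layer $n$ and to zero elsewhere. By \eqref{eq:Z}, $z_a$ commutes with $b_{wa'x}$ whenever $a$ and $a'$ have the same layer.

\begin{lem}\label{lem:rel}
Let $a\neq a'\in A_j$ have the same layer, and let $x,x'\in A_{j+1}$. Put
\[
r:=wax,\quad r':=wa'x',\quad s:=wa(x+\varphi_j(a-a')),\quad s':=wa'(x'+\varphi_j(a'-a)).
\]
Then
\[
b_r^{-1}b_{r'}=\big(z_{a'}^{-u_j(a'-a)}b_{s'}\big)\big(z_a^{-u_j(a-a')}b_s\big)^{-1}.
\]
\end{lem}
\begin{proof}
On the prefixes of $s$, the portrait $\beta_{r'}$ vanishes, except for the value $-\varphi_j(a-a')$ at $wa$. Since $a$ and $a'$ have the same layer, $r'$ lies in no set $D(r_l)$. So \eqref{eq:action} gives $b_{r'}s=r$. In the same way, $b_ss'=r'$. Since $b_s$ fixes $s$, Lemma~\ref{lem:rules} and \eqref{eq:first} now yield
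\[
\beta_{r'}\circ b_s=\beta_{s'}+\sum_l u_{l,r'}(s)\,\gamma_{l,s}=\beta_{s'}+u_j(a-a')\,\gamma_{j,s}.
\]
The element $z_a$ fixes $r$ and $r'$, so \eqref{eq:product} gives
\[
z_a^{-u_j(a-a')}\,b_{r'}b_s=[\delta_r+\delta_{r'},\ \beta_s+\beta_{s'}].
\]
The right side is symmetric in $(a,x)$ and $(a',x')$. It therefore also equals $z_{a'}^{-u_j(a'-a)}b_rb_{s'}$. As $z_a$ and $z_{a'}$ commute with all elements involved, the lemma follows.
\end{proof}

For $0\sleq n<N$, define
\[
L_n:=\Av_{i\in I}b_{w(n,i)}\qquad\text{and}\qquad \bar L_n:=\Av_{\kappa\in J}t_n(\kappa)L_nt_n(\kappa)^{-1},
\]
so that $B_w=\Av_nL_n$. For $-1\sleq n<N$, let $\Pi_n$ be the orthogonal projection onto the vectors fixed by all $t_{n'}(\kappa)$ with $n<n'<N$ and $\kappa\in J$. These projections increase with $n$. By \eqref{eq:Z}, $\Pi_n$ commutes with $L_n$ and $\bar L_n$. It also commutes with $E_R$.

\begin{lem}\label{lem:layer}
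For $0\sleq n<N$,
\begin{enumerate}[(a)]
\item $\|\bar L_nE_R\|\sleq\theta_{j+1}(R+1)+N^{-1/2}$, and
\item $\|L_n(1-\Pi_n)\|\sleq2/5+N^{-1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $J_0$ be either $J$ or $\{0\}$. For $y=(l,\mu)\in\{0,\dots,N_{j+1}-1\}\times\F$, set
\[
S_i(y):=z_{(n,i)}^{-\mu}\Av_{\kappa\in J_0}b_{w(n,i)(l,\kappa)}.
\]
Averaging Lemma~\ref{lem:rel} over $x,x'\in J_0$ gives \eqref{eq:swap}, so Lemma~\ref{lem:mix} applies. Its operator $M$ is
\[
M=\Av_{i\in I}q_iM_i,\qquad\text{where } M_i:=\Av_{0\sleq l<N_{j+1}}\ \Av_{\kappa\in J_0}b_{w(n,i)(l,\kappa)}
\]
and $q_i$ is the projection onto the vectors fixed by $z_{(n,i)}$.

\medskip\noindent
(a) Take $J_0=J$. Then $L=\bar L_n$ by \eqref{eq:Z}, and $M_i=B_{w(n,i)}$. Each $b_r$ changes the size of a support by at most one, so $E_RM_i=E_RM_iE_{R+1}$. As $q_i$ commutes with $E_R$, we obtain $\|E_RM\|\sleq\theta_{j+1}(R+1)$.

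\medskip\noindent
(b) Take $J_0=\{0\}$, so that $L=L_n$. Let $Z_n\sleq Z$ be the finite subgroup given by the functions supported in the layers $n+1,\dots,n+N$. It commutes with every $M_i$. It contains the elements $z_{(n,i)}$ and the elements $t_{n'}(\kappa)$ which define $\Pi_n$. The range of $1-\Pi_n$ is thus an orthogonal sum of eigenspaces of characters $e\circ\chi$, where $\chi:Z_n\to\F$ is a homomorphism which does not vanish on all of these $t_{n'}(\kappa)$.

Fix such a $\chi$. The coordinates of $\omega_j(l,\cdot)$ are quadratic forms, so $\omega_j(l,i'-i)-\omega_j(l,i)$ is an affine function of $i$ for all $l$ and $i'$. Consequently,
\[
\chi(z_{(n,i)})=\sum_{l=1}^{N}\chi\big(t_{n+l}(\omega_j(l,i))\big)+(\text{an affine function of } i).
\]
The sum on the right is a linear combination of pairwise distinct monomials of degree two, and its coefficients are not all zero. By the Schwartz--Zippel lemma, $\chi(z_{(n,i)})=0$ for at most $2/5$ of the elements $i\in I$. For all other $i$, the projection $q_i$ vanishes on the eigenspace. Each eigenspace is invariant under $M$, so $\|(1-\Pi_n)M\|\sleq2/5$.
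\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rec}]
Write $L_n=K_n+O_n$, where
\[
K_n:=\bar L_n\Pi_n+L_n(1-\Pi_n)\qquad\text{and}\qquad O_n:=(L_n-\bar L_n)\Pi_n.
\]
The operator $E_RK_nE_R$ is block diagonal with respect to $\Pi_n$, so Lemma~\ref{lem:layer} gives
\[
\|E_RK_nE_R\|\sleq\max\{\theta_{j+1}(R+1),\,2/5\}+N^{-1/2}.
\]

Since $t_n(\kappa)\Pi_{n-1}=\Pi_{n-1}$ for all $\kappa$, we have $\Pi_{n-1}O_n\Pi_{n-1}=0$. Also $O_n=\Pi_nO_n\Pi_n$. Putting $p_n:=\Pi_n-\Pi_{n-1}$, we deduce
\[
O_n=p_nO_n+\Pi_{n-1}O_np_n.
\]
The projections $p_n$ are mutually orthogonal, and $\|O_n\|\sleq2$. Lemma~\ref{lem:proj} thus gives $\|\Av_nO_n\|\sleq4N^{-1/2}$. Adding the two estimates proves the proposition.
\end{proof}

\begin{thm}\label{thm:H}
The operator $\Av_{a\in Y_1}aba^{-1}$ has norm at most $4/5$ on $\ell^2(V)$. In particular, $H$ is not amenable as an abstract group.
\end{thm}
\begin{proof}
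By \eqref{eq:conj}, this operator is $B_w$ for $w$ the root, so its norm is $\sup_R\theta_1(R)$. Fix $R$. Iterating Proposition~\ref{prop:rec} gives, for every $k$,
\[
\theta_1(R)\sleq\max\{\theta_{k+1}(R+k),\,2/5\}+5\sum_{j\geq1}5^{-(j+3)/2}.
\]
The last term equals $1/(5-\sqrt5)<2/5$. By Lemma~\ref{lem:deep}, $\theta_{k+1}(R+k)\to0$ as $k\to\infty$. Hence $\theta_1(R)\sleq4/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:G} and Theorems~\ref{thm:Hk} and~\ref{thm:H}, it only remains to see that $H$ is discrete. Let $H_\infty$ be the limit in $\Sub(G)$ of a subsequence of $(H_k)$. Since $c_k\to b$, we have $H\sleq H_\infty$. Since $U$ is open and meets every $H_k$ trivially, it meets $H_\infty$ trivially. So $H_\infty$ and $H$ are discrete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) This is the limit argument of \cite{CM14}. Let $G$ act continuously and affinely on a non-empty compact convex set, and let $x_k$ be a point fixed by $H_k$. Every cluster point of $(x_k)$ is fixed by $A$ and, as $c_k\to b$, by $b$.

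\medskip\noindent
(b) The limit $H_\infty$ above is discrete and contains $H$, so it is not amenable.

\medskip\noindent
(c) The group $G$ acts vertex transitively, with compact open stabilizers, on a connected locally finite graph; see \cite{KM08}. Let $\mathcal T$ be the universal cover of this graph, a regular tree. Let $\tilde G\sleq G\times\Aut(\mathcal T)$ be the closed subgroup of pairs $(g,\tilde g)$ in which $\tilde g$ lifts $g$. Then $G$ is the quotient of $\tilde G$ by the discrete group of deck transformations. The map $\tilde G\to\Aut(\mathcal T)$ is proper, so it has compact kernel and closed image. The group $\Aut(\mathcal T)$ is amenable at infinity, see \cite[\S1]{CM14}, and Theorem~\ref{thm:CM} gives $\tilde G\in\X$.
\end{proof}

\begin{rmk}
By \cite[Theorems 5 and 6]{CM14}, our example separates several analytic conditions. There is a left $H$-invariant mean on the bounded right uniformly continuous functions on $G$, but none on the bounded continuous functions. There is also a $G$-equivariant unital positive map $L^\infty(G)\to L^\infty(G/H)$, but no $G$-equivariant conditional expectation.

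Theorems~\ref{thm:W} and~\ref{thm:CM} show that $G\notin\Y$ and that $G$ is not amenable at infinity. The latter means that $G$ is not exact \cite{BCL17}. Unlike the non-exact groups of Gromov \cite{G03} and Osajda \cite{O20}, it is obtained without small cancellation theory.

We do not settle whether $\X$ is stable under group extensions, the question pursued in \cite{W17}. Nor do we settle Question~\ref{quest}(2) for Neretin's group, or its analogue for locally elliptic subgroups; see \cite[\S1]{CM18}.
\end{rmk}

\end{document}
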